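# Centres of aspherical groups and large finite group actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the centre of a group of type FP is finitely generated, and that its inner automorphism group has a bound on the orders of finite subgroups. This applies to the fundamental group of every closed aspherical manifold. It removes two of the three hypotheses in Daura Serrano's theorem on finite group actions on such manifolds, and we also weaken the third. Finally, we prove that the discrete degree of symmetry of every closed connected manifold is at most its dimension. If equality holds and the fundamental group is residually finite, the manifold is a torus.

## 1. Introduction

Manifolds are topological and actions are continuous. A group is *Minkowski* if its finite subgroups have bounded order. It is *Jordan* if its finite subgroups have abelian subgroups of bounded index. A group is of *type FP* over a ring if the trivial module has a finite resolution by finitely generated projective modules. Fundamental groups of closed aspherical manifolds are of type FP over $\mathbb Z$.

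Let $M$ be a closed connected manifold.

- $\operatorname{disc-sym}(M)$ is the largest $r$ such that $(\mathbb Z/m)^r$ acts effectively on $M$ for arbitrarily large $m$.
- $M$ is *almost asymmetric* if $\operatorname{Homeo}(M)$ is Minkowski.
- $M$ has *few stabilizers* if, for some $c$, every finite group acting effectively on $M$ has a subgroup of index at most $c$ with at most $c$ distinct point stabilizers.

### Previous results

**Theorem (Daura Serrano [D, Theorem 1.6]).** *Let $M$ be a closed connected aspherical $n$-manifold with fundamental group $\pi$. Assume that*

*(H1) the centre $Z(\pi)$ is finitely generated, and*

*(H2) $\operatorname{Out}(\pi)$ is Minkowski.*

*Then:*

1. *$\operatorname{Homeo}(M)$ is Jordan.*
2. *$\operatorname{disc-sym}(M)\le\operatorname{rank}Z(\pi)\le n$, and $\operatorname{disc-sym}(M)=n$ if and only if $M\cong T^n$.*
3. *If $\chi(M)\ne0$, then $M$ is almost asymmetric.*
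4. *If also (H3) $\operatorname{Aut}(\pi)$ is Minkowski, then $M$ has few stabilizers.*

Whether (H1) always holds is an old problem, recorded as open in [LR, Remark 3.1.19], [HLLR] and [D].

Mundet i Riera asked whether every closed connected $n$-manifold satisfies $\operatorname{disc-sym}(M)\le n$, with equality only for $T^n$ [M1, Question 1.1]. The best general bound I know of is his bound $3n/2$. He observed that for free actions the bound $n$ follows from work of Carlsson and Baumgartner. He also proved the bound $n$ for manifolds with a map of nonzero degree to $T^n$. For these he showed that equality forces the universal abelian cover to be acyclic, and forces $M\cong T^n$ when $\pi_1M$ is virtually solvable. Maps to nilmanifolds are studied in [D2].

### New results

**Theorem A.** *Let $\pi$ be a group of type FP over $\mathbb Z$. Then $Z(\pi)$ is finitely generated and $\operatorname{Inn}(\pi)=\pi/Z(\pi)$ is Minkowski. Moreover, $\operatorname{Inn}(\pi)$ is of type $FP_\infty$ over $\mathbb Z$, and*
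$$\operatorname{cd}_{\mathbb Q}\operatorname{Inn}(\pi)\le \operatorname{cd}_{\mathbb Q}\pi-\operatorname{rank}Z(\pi).$$

An extension of Minkowski groups is Minkowski. So (H1) always holds, and (H2) implies (H3).

**Theorem B.** *Let $M$ be any closed connected $n$-manifold.*

*(a) If $q$ is a power of a prime $p$, $q>\dim H^*(M;\mathbb F_p)$, and $(\mathbb Z/q)^r$ acts effectively on $M$, then $r\le n$. In particular, $\operatorname{disc-sym}(M)\le n$.*

*(b) If $\operatorname{disc-sym}(M)=n$, then $H_1(M;\mathbb Z)\cong\mathbb Z^n$, the universal abelian cover of $M$ is acyclic, and every finite quotient of $\pi_1M$ is abelian. If in addition $\pi_1M$ is residually finite or virtually solvable, then $M\cong T^n$.*

The action of $(\mathbb Z/2)^{n+1}$ on $S^n$ shows that the inequality on $q$ must be strict.

The next theorem is the improved form of Daura Serrano's theorem.

**Theorem C.** *Let $M$ be a closed connected aspherical $n$-manifold with fundamental group $\pi$.*

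1. *If $\operatorname{Out}(\pi)$ is Jordan, then $\operatorname{Homeo}(M)$ is Jordan.*
2. *Always $\operatorname{disc-sym}(M)\le n$. If $\operatorname{Out}(\pi)$ is Minkowski or $\pi$ is residually finite, equality holds exactly when $M\cong T^n$. If $\operatorname{Out}(\pi)$ is Minkowski, then $\operatorname{disc-sym}(M)\le\operatorname{rank}Z(\pi)\le n$.*
3. *If $\operatorname{Aut}(\pi)$ is Minkowski and $\chi(M)\neq0$, then $M$ is almost asymmetric.*
4. *If $\operatorname{Aut}(\pi)$ is Minkowski, then $M$ has few stabilizers.*

*In particular, all four conclusions of Daura Serrano's theorem follow from (H2) alone.*

Two further consequences appear in Section 3. One is the "central part of Burghelea's conjecture" from [HLLR]. The other is the vanishing of the simplicial volume of closed aspherical manifolds whose fundamental group has nontrivial centre.

I do not prove that $\operatorname{Out}(\pi)$ is always Jordan or Minkowski. Nor do I settle the equality case of Mundet's question for arbitrary fundamental groups.

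### Sources of the methods

Theorem A combines Eisenbud's matrix factorizations [E] with a vanishing statement, Proposition 2.1. That statement is a special case of the sparse-chain theorem in OpenAI's preprint on the Bass conjecture [O, Theorem 2.1], and I do not claim it as new. The idea of comparing the volume $1/m!$ of a simplex with an exponential count of simplices is also due to [O].

To be independent of that preprint, I give a different, short proof of Proposition 2.1. It uses exponentially shifted Voronoi cells, as in [MPX], and Moser–Tardos resampling [MT].

The survey [M2] refers to work in preparation on free actions, which may overlap with the analysis of free actions in Section 4.3.

## 2. Cycles with bounded steps

Let $C_*(\Gamma)$ be the homogeneous bar complex of a group $\Gamma$, with basis the tuples $(g_0,\dots,g_m)$. Its coinvariants compute $H_*(\Gamma)$. For $S\subset\Gamma$, call a tuple an *$S$-step simplex* if $g_{i-1}^{-1}g_i\in S$ for all $i$.

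**Proposition 2.1.** *Let $S\subset\Gamma$ be finite. For all sufficiently large $m$, every cycle in $C_m(\Gamma;\mathbb R)_\Gamma$ that is a linear combination of $S$-step simplices is zero in $H_m(\Gamma;\mathbb R)$.*

We need an invariant form of the local lemma; compare [Be]. Let $\Gamma$ act on $[0,\infty)^\Gamma$ by $(gw)_v=w_{g^{-1}v}$.

**Lemma 2.2.** *Let $\Gamma$ be countable. Let $A\subset[0,\infty)^\Gamma$ be a Borel set depending only on the coordinates in a finite nonempty set $B$, and let $D\ge|BB^{-1}|$. Suppose $A$ has probability $p\le1/(8D)$ for some independent identically distributed coordinates. Then some $\Gamma$-invariant probability measure gives $\bigcup_g gA$ measure zero.*

*Proof.* Call $g,h$ adjacent if $gB\cap hB\ne\emptyset$. Each $g$ is adjacent to at most $D$ elements, including itself. For each $v$, take an infinite list of independent samples, and start with $w_v$ equal to its first entry.

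In each round, give all elements of $\Gamma$ fresh independent uniform priorities. Call $g$ active if its priority exceeds those of all other elements adjacent to it. If $g$ is active and $w\in gA$, *resample $g$*: replace $w_v$ by the next entry of its list, for every $v\in gB$. Distinct elements resampled in one round are not adjacent.

To a resampling of $g$ associate a finite labelled tree. Start with a root labelled $g$ and go backwards through the earlier rounds. Whenever a resampled element $h$ is adjacent to the label of a vertex already present, attach a vertex labelled $h$ below a deepest such vertex.

Of two vertices with adjacent labels, the one from the earlier round is strictly deeper. Consider a vertex labelled $h$, and $v\in hB$. The number of earlier changes of $w_v$ equals the number of deeper vertices whose label $h'$ satisfies $v\in h'B$. So the tree determines which list entries were examined at each vertex, and different vertices examine disjoint sets of entries. A given tree with $j$ vertices therefore occurs with probability at most $p^j$.

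There are at most $(4D)^j$ possible trees with $j$ vertices and root label $g$. Different resamplings of $g$ give different trees, since the $i$-th has exactly $i$ vertices labelled $g$. Hence the expected number of resamplings of $g$ is at most $\sum_{j\ge1}(4Dp)^j\le1$.

Almost surely, then, every coordinate stabilizes. Every $g$ is active infinitely often, so the limit lies in no $gA$. The law of the limit is $\Gamma$-invariant. ∎

*Proof of Proposition 2.1.* We may assume that $1\in S=S^{-1}$ and, passing to a subgroup, that $S$ generates $\Gamma$. Let $d$ be the left-invariant word metric and put $b=\max(2,|S|)$. Let $B$ be the ball of radius $3m$ about $1$. Then $|B|\le b^{3m}$ and $|BB^{-1}|\le D:=b^{6m}$.

Let $\Delta$ be the set of finitely supported probability vectors $t=(t_g)_{g\in\Gamma}$. A tuple $\sigma$ defines an affine map from a standard simplex to $\Delta$, with image $|\sigma|$. For $w\in[0,\infty)^\Gamma$ and $v\in\Gamma$, put
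$$F_v(t)=\sum_g t_g\,d(v,g),\qquad a_v(w,t)=w_v-F_v(t).$$

**Step 1: ties are rare.** Let the $w_v$ be independent exponential variables of rate $\lambda=12\log b$. Their density $f$ and tail function $Q(x)=\Pr(w_v>x)$ satisfy $f\le\lambda Q$.

For $\eta\ge0$, let $T_\eta$ be the following event: there are an $S$-step $m$-simplex $\sigma$ starting at $1$, a point $t\in|\sigma|$, and $m+1$ distinct $v\in B$ with
$$a_v(w,t)\ge\max_{u\in B}a_u(w,t)-\eta .$$
By compactness these events are closed and $\bigcap_{\eta>0}T_\eta=T_0$. We claim that
$$\Pr(T_0)\le b^m\lambda^m\frac{(m+1)^{(m+1)/2}}{(m+1)!}.\tag{1}$$

Fix one of the at most $b^m$ simplices $\sigma=(g_0,\dots,g_m)$. Parametrize it by
$$t(s)=\delta_{g_0}+\sum_i s_i(\delta_{g_i}-\delta_{g_{i-1}}),\qquad s\in\Sigma=\{1\ge s_1\ge\dots\ge s_m\ge0\}.$$
The region $\Sigma$ has volume $1/m!$, and $|\partial F_v/\partial s_i|\le1$.

For $I\subset B$ with $|I|=m+1$, consider the affine map
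$$(s,y)\longmapsto\big(y+F_v(t(s))\big)_{v\in I}.$$
By Hadamard's inequality its Jacobian has absolute value at most $J=(m+1)^{(m+1)/2}$. If the Jacobian is zero, the elements of $I$ tie somewhere on $|\sigma|$ with probability zero. Otherwise, by change of variables, the probability that they tie for the maximum somewhere on $|\sigma|$ is at most
$$J\int_\Sigma\int_{\mathbb R}\ \prod_{v\in I}f_v\prod_{v\in B\setminus I}(1-Q_v)\,dy\,ds .$$
Here $f_v$ and $Q_v$ are the values of $f$ and $Q$ at $y+F_v(t(s))$. The sum of the integrands over all $I$ is at most
$$\frac{\lambda^m}{m+1}\sum_I\sum_{u\in I}f_u\prod_{v\in I\setminus\{u\}}Q_v\prod_{v\in B\setminus I}(1-Q_v).$$
For fixed $s$, the double sum is either empty or is the density at $y$ of the $(m+1)$-st largest of the independent variables $a_v(w,t(s))$, $v\in B$. Its integral over $y$ is thus at most $1$. This proves (1).

The right side of (1) is $\exp(-\tfrac12m\log m+O(m))$. Also $\Pr(\max_Bw_v>m)\le b^{-9m}$. So for every large $m$ there is $\eta\in(0,1)$ such that
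$$A=T_\eta\cup\{\max\nolimits_Bw_v>m\}$$
has probability at most $1/(8D)$. Call $w$ *good* if it lies in no translate of $A$. Good configurations belong to $[0,m]^\Gamma$. By Lemma 2.2, they carry a $\Gamma$-invariant probability measure $\mu$.

**Step 2: lowering the dimension.** Choose a smooth function $\theta\ge0$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[\eta,\infty)$. For $w\in[0,m]^\Gamma$, define $\rho_w:\Delta\to\Delta$ by
$$\rho_w(t)_v=\frac{\varphi_v}{\sum_u\varphi_u},\qquad \varphi_v=\prod_{u\in\Gamma}\theta\big(a_u(w,t)-a_v(w,t)\big).$$
On any fixed simplex, $a_v\to-\infty$ as $v\to\infty$, uniformly in $w$ and $t$. So the sums and products are finite there, and the denominator is at least $1$. Thus, on each simplex, $\rho_w(t)$ is a smooth function of $t$ and of finitely many coordinates of $w$. Also $\rho_{gw}(gt)=g\rho_w(t)$.

Let $w$ be good, let $\sigma$ be an $S$-step $m$-simplex starting at $g$, and let $t\in|\sigma|$. If $\varphi_v\ne0$, then $a_v>\max_ua_u-\eta$. Since $a_g\ge-m$ and $a_v\le2m-d(v,g)$, this forces $v\in gB$. As $w\notin gT_\eta$, we conclude that
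$$\rho_w(t)\text{ has at most }m\text{ nonzero coordinates.}\tag{2}$$

**Step 3: averaging.** Every class in $H^m(\Gamma;\mathbb R)$ is represented by an invariant alternating cocycle $\omega$. On the finite-dimensional faces of $\Delta$, define the invariant form
$$\Omega=\sum_{v_0,\dots,v_m}\omega(v_0,\dots,v_m)\,t_{v_0}\,dt_{v_1}\wedge\dots\wedge dt_{v_m}.$$
The cocycle identity writes $\omega(v_0,\dots,v_m)$ as a sum of terms each independent of one $v_i$. Since $\sum_vdt_v=0$, this gives $d\Omega=0$. For any $(m+1)$-tuple $\sigma$, we have $\sigma^*\Omega=m!\,\omega(\sigma)\,dx_1\wedge\dots\wedge dx_m$, so $\int_\sigma\Omega=\omega(\sigma)$.

For an $(m-1)$-simplex $\tau$, let $\beta_w(\tau)$ be the integral of $\Omega$ over the straight-line homotopy from $\rho_w\circ\tau$ to $\tau$. It is continuous in $w\in[0,m]^\Gamma$, and $\beta_{gw}(g\tau)=\beta_w(\tau)$. Stokes' theorem gives
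$$\omega(\sigma)-\int_{\rho_w\circ\sigma}\Omega=\beta_w(\partial\sigma).$$

If $w$ is good and $\sigma$ is $S$-step, the integral vanishes. Indeed, each nonzero term of $\Omega$ involves $m+1$ distinct coordinates. By (2), at each interior point of the simplex one of these coordinates of $\rho_w\circ\sigma$ is zero. Being nonnegative, it also has zero differential there.

So the invariant cochain $\beta=\int\beta_w\,d\mu(w)$ satisfies $\omega(\sigma)=\beta(\partial\sigma)$ for all $S$-step $m$-simplices. Hence every cohomology class vanishes on the given cycle, and the cycle is a boundary. ∎

## 3. Proof of Theorem A

**Lemma 3.1.** *Let $\Lambda$ be of type FP over $\mathbb Q$, and let $z\in\Lambda$ be central of infinite order. Then $\Gamma=\Lambda/\langle z\rangle$ is of type FP over $\mathbb Q$, and $\operatorname{cd}_{\mathbb Q}\Gamma\le\operatorname{cd}_{\mathbb Q}\Lambda-1$.*

*Proof.* Put $R=\mathbb Q\Lambda$ and $t=z-1$. Then $t$ is a central non-zero-divisor, and $\bar R=R/tR=\mathbb Q\Gamma$.

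**A periodic resolution.** Starting from $K_0=\mathbb Q$, choose exact sequences of $\bar R$-modules
$$0\to K_{i+1}\to\bar R^{\,n_i}\to K_i\to0$$
with $n_i$ finite. This is possible inductively: $\bar R$ and $K_i$ are of type FP over $R$, so $K_{i+1}$ is too, and in particular it is finitely generated. Moreover,
$$\operatorname{pd}_RK_{i+1}\le\max(1,\operatorname{pd}_RK_i-1).$$
So some $K=K_i$ has a resolution $0\to P_1\xrightarrow{\alpha}P_0\to K\to0$ by finitely generated projective $R$-modules.

Since $tK=0$, there is $\beta:P_0\to P_1$ with $\alpha\beta=t$. Then $\beta$ is injective, and $\beta\alpha=t$ because $\alpha$ is injective. Reduction modulo $t$ gives a complex
$$\cdots\xrightarrow{\ \alpha\ }\bar P_0\xrightarrow{\ \beta\ }\bar P_1\xrightarrow{\ \alpha\ }\bar P_0\to K\to0.$$
It is exact, because $\alpha x=ty$ implies $x=\beta y$, and $\beta y=tx$ implies $y=\alpha x$. Splicing gives an eventually periodic resolution $L_*$ of $\mathbb Q$ by finitely generated projective $\mathbb Q\Gamma$-modules.

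**Bounded steps.** Add complements to make the modules of $L_*$ finitely generated and free, keeping the periodicity. Extend the differentials and the augmentation $\varepsilon$ by zero. The resulting complex involves only finitely many matrices. Let $S\subset\Gamma$ be a finite set containing the supports of all their entries.

Define an equivariant chain map $\phi$ from this complex to $C_*(\Gamma;\mathbb Q)$ as follows. On a basis element $x$ of degree $0$, put $\phi(x)=\varepsilon(x)\cdot(1)$. In higher degrees put
$$\phi(x)=1*\phi(\partial x),\qquad\text{where } 1*(g_0,\dots,g_j)=(1,g_0,\dots,g_j).$$
By induction, $\phi(x)$ is a combination of $S$-step simplices starting at $1$.

The restriction of $\phi$ to $L_*$ is an augmentation-preserving map of projective resolutions, hence a homotopy equivalence. So every homology class of $\Gamma$ is represented by a combination of $S$-step simplices. By Proposition 2.1, $H_m(\Gamma;\mathbb R)=0$ for large $m$. In particular, the Euler class $e\in H^2(\Gamma;\mathbb Q)$ of the extension $\Lambda\to\Gamma$ is nilpotent.

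**The dimension.** For any $\mathbb Q\Gamma$-module $W$, there is the Gysin sequence
$$H^{i+1}(\Lambda;W)\to H^i(\Gamma;W)\xrightarrow{\ \cup e\ }H^{i+2}(\Gamma;W).$$
Cup product with $e$ is thus injective for all $i\ge\operatorname{cd}_{\mathbb Q}\Lambda$. Since $e$ is nilpotent, $H^i(\Gamma;W)=0$ for these $i$. This proves the dimension bound, and truncating $L_*$ gives type FP. ∎

We will use Schur's theorem in the following form: a torsion-free group whose centre has finite index is abelian.

*Proof of Theorem A.* The group $\pi$ is torsion-free, and $Z=Z(\pi)$ has finite rank $k\le\operatorname{cd}\pi$. Choose $Z_0\cong\mathbb Z^k$ in $Z$ and put $\Gamma=\pi/Z_0$. Applying Lemma 3.1 $k$ times gives $\operatorname{cd}_{\mathbb Q}\Gamma\le\operatorname{cd}_{\mathbb Q}\pi-k$.

The Koszul complex of $Z_0$ shows that $\mathbb Z\Gamma$ is of type FP over $\mathbb Z\pi$. As in Lemma 3.1, the successive syzygies of $\mathbb Z$ over $\mathbb Z\Gamma$ can therefore be chosen finitely generated. So $\Gamma$ is of type $FP_\infty$ over $\mathbb Z$. Fix $j\ge1$ with $2j>\operatorname{cd}_{\mathbb Q}\Gamma$. Then $H^{2j}(\Gamma;\mathbb Z)$ is finite, of order $N$ say.

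We now bound the finite subgroups $F\le\Gamma$; this step is a special case of a result of Kropholler [K]. The preimage $A\le\pi$ of $F$ is isomorphic to $\mathbb Z^k$, by Schur's theorem. So $F$ is abelian with at most $k$ generators.

For $\ell\in\operatorname{Hom}(Z_0,\mathbb Z)$, let $e_\ell\in H^2(\Gamma;\mathbb Z)$ be the image under $\ell$ of the class of the extension $\pi\to\Gamma$. Suppose $F$ is cyclic. The map $\ell\mapsto e_\ell|_F$ is the connecting map
$$\operatorname{Hom}(Z_0,\mathbb Z)\to\operatorname{Ext}(F,\mathbb Z)=H^2(F;\mathbb Z),$$
which is onto because $\operatorname{Ext}(A,\mathbb Z)=0$. So some $e_\ell^j$ restricts to a generator of $H^{2j}(F;\mathbb Z)\cong\mathbb Z/|F|$, and $|F|$ divides $N$.

Every finite subgroup of $\Gamma$ therefore has order at most $N^k$. The abelian torsion group $Z/Z_0\le\Gamma$ must then be finite, so $Z$ is finitely generated. Taking $Z_0=Z$ gives the remaining assertions. ∎

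**Corollary 3.2.** *Let $M$ be a closed connected aspherical $n$-manifold with fundamental group $\pi$.*

*(a) For every central $z$, the group $\pi/\langle z\rangle$ has finite rational cohomological dimension. Thus the central part of Burghelea's conjecture, a hypothesis of the main theorem of [HLLR], always holds.*

*(b) If $M$ is oriented and $Z(\pi)\ne1$, then $M$ has simplicial volume zero.*

*Proof.* Part (a) follows from Lemma 3.1. For (b), Theorem A gives $H_n(\pi/Z(\pi);\mathbb R)=0$. By Gromov's mapping theorem [G], a surjection with amenable kernel preserves the $\ell^1$-seminorm on real homology. ∎

## 4. Proof of Theorem B

This section is independent of Sections 2 and 3. Cohomology of compact spaces means sheaf cohomology.

### 4.1. Free actions

Let $q$ be a power of $p$, and put $\mathbb F=\mathbb F_p$ and $G=(\mathbb Z/q)^r$. Then
$$R=\mathbb FG=\mathbb F[x_1,\dots,x_r]/(x_1^q,\dots,x_r^q)$$
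is a local ring with maximal ideal $\mathfrak m=(x_1,\dots,x_r)$. For $1\le a\le q$, put $W_a=R/(x_1^a,\dots,x_r^a)$. In particular $W_1=\mathbb F$.

**Lemma 4.1.** *Let $G$ act freely on a nonempty compact metrizable space $X$ with $h=\dim H^*(X;\mathbb F)<\infty$. If $a+h\le q$ and $i<r$, the projection $W_{a+h}\to W_a$ induces the zero map*
$$H^i(X/G;W_{a+h})\to H^i(X/G;W_a).$$
*Consequently, if $q>h$ and $X$ has mod $p$ cohomological dimension at most $d$, then $r\le d$.*

*Proof.* In one variable, the projection $\mathbb F[x]/(x^{a+1})\to\mathbb F[x]/(x^a)$ kills the invariants, so it is zero on $H^0(\mathbb Z/q;-)$. In degree $s<r$, every Künneth summand of $H^s(G;W_{a+1})$ has a factor $H^0$. Hence $H^s(G;W_{a+1})\to H^s(G;W_a)$ is zero for $s<r$.

An $R$-module $V$ of dimension $v$ has $v$ composition factors, all trivial. By induction and the long exact sequence,
$$H^s(G;V\otimes W_{a+v})\to H^s(G;V\otimes W_a)$$
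is zero for $s<r$.

Now use the Cartan–Leray spectral sequence, which is natural in $W$:
$$H^s(G;H^j(X;\mathbb F)\otimes W)\Rightarrow H^{s+j}(X/G;W).$$
In total degree $i<r$, lowering the index of $W_a$ by $\dim H^j(X;\mathbb F)$ kills the filtration quotient in row $j$. Doing this for each row in turn, from the top, proves the first claim.

For the second claim, note that $X/G$ is locally homeomorphic to $X$, so it has cohomological dimension at most $d$. Let $i\le d$ be maximal with $H^i(X/G;\mathbb F)\ne0$. Then $H^{i+1}(X/G;W)=0$ for every finite-dimensional $R$-module $W$. So $H^i(X/G;W_{h+1})\to H^i(X/G;\mathbb F)$ is onto, hence nonzero. Therefore $i\ge r$. ∎

### 4.2. The inequality

We use the following facts from Smith theory [Bo, Chapters III, V, XIII], [Bre]. Let an elementary abelian $p$-group $H$ act effectively on $M$.

- The components of $M^H$ are mod $p$ cohomology manifolds, and $\dim H^*(M^H;\mathbb F)\le\dim H^*(M;\mathbb F)$.
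- The fixed components of an element of order $p$ have positive codimension. The codimension is not $1$ if the element preserves an orientation of $M$.
- Fix $x\in M^H$, and for $L\le H$ let $n(L)$ be the dimension of $M^L$ at $x$. Borel's formula, applied to $H/L$ acting on $M^L$, says
$$n(L)-n(H)=\sum_{L\le H',\ [H:H']=p}\big(n(H')-n(H)\big).$$

Let $H$ have rank $s$, and let $\mathcal H$ be the set of index $p$ subgroups $H'$ with $n(H')>n(H)$. By Borel's formula, their intersection $L$ has $n(L)=n$, so $L$ is trivial. Thus $|\mathcal H|\ge s$ and
$$n(H)\le n-s.\tag{3}$$

Suppose $s\ge1$ and equality holds in (3). Then $\mathcal H$ consists of $s$ independent hyperplanes, each contributing $1$. The intersection of $s-1$ of them has order $p$ and has a fixed component of dimension $n-1$. So (3) is strict if $s\ge1$ and $H$ preserves an orientation.

*Proof of Theorem B(a).* Let $G=(\mathbb Z/q)^r$. Choose an elementary abelian $H\le G$, maximal subject to $M^H\ne\emptyset$, and let $s$ be its rank. Choose $G'\cong(\mathbb Z/q)^{r-s}$ in $G$ with $G'\cap H=0$.

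By maximality of $H$, the group $G'$ acts freely on $M^H$. Lemma 4.1 and (3) give $r-s\le n-s$, so $r\le n$.

The numbers $\dim H^*(M;\mathbb F_p)$ are bounded independently of $p$, and the largest prime power dividing $m$ tends to infinity with $m$. Hence $\operatorname{disc-sym}(M)\le n$. ∎

The strict form of (3) also shows:

$(*)$ *If $r=n$ in Theorem B(a) and $G$ preserves an orientation, then the action is free.*

### 4.3. The equality case

Assume $\operatorname{disc-sym}(M)=n\ge1$. In Steps 1–3, assume also that $M$ is orientable.

By Minkowski's theorem, the automorphism group of a finitely generated abelian group is Minkowski. A subgroup of index at most $c$ in an abelian group $A$ contains $c!A$. Hence, for arbitrarily large prime powers $q$, the group $G=(\mathbb Z/q)^n$ acts effectively on $M$ and trivially on $H_*(M;\mathbb Z)$.

Put $h=\dim H^*(M;\mathbb F)$. Take $q>2h$ and $q>|\operatorname{Tors}H_1(M;\mathbb Z)|$. By $(*)$ the action is free, so $N=M/G$ is a closed orientable manifold.

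**Step 1: $b_1(N;\mathbb F)=n$ and $b_2(N;\mathbb F)\le\binom n2$.**

The manifold $N$ has the homotopy type of a finite complex. So there is a complex $P$ of finitely generated free $R$-modules with $H_*(N;W)=H_*(P\otimes_RW)$, naturally in $W$. As $R$ is local, we may assume $\partial P\subset\mathfrak mP$. Then $\operatorname{rank}P_j=b_j(N;\mathbb F)$, $P_0=R$ and $\partial P_1=\mathfrak m$.

Write $P(a)=P\otimes_RW_a$. Poincaré duality and Lemma 4.1 give:

$(**)$ *For $j\ge1$ and $a+h\le q$, every $j$-cycle of $P(a+h)$ maps to a boundary in $P(a)$.*

Put $c=h+1$. The differential of $P(1)$ is zero, so for $j\ge1$ every $j$-cycle of $P(c)$ lies in $\mathfrak mP_j(c)$. Hence $b_j(N;\mathbb F)$ is the minimal number of generators of the module $\partial P_j(c)$.

For $j=1$ this module is $\mathfrak mW_c$, which needs exactly $n$ generators. So $P_1$ has a basis $e_1,\dots,e_n$ with $\partial e_i=x_i$.

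The kernel of $P_1\to R$ is generated by the elements $x_ie_j-x_je_i$ and $x_i^{q-1}e_i$. The latter vanish in $P(c)$. The former are boundaries in $P(c)$ by $(**)$, since $c+h\le q$. So $\partial P_2(c)$ is generated by the $\binom n2$ elements $x_ie_j-x_je_i$ with $i<j$.

**Step 2: roots of deck transformations.** Consider the exact sequence
$$H_2(N;\mathbb Z/q)\to H_2(G;\mathbb Z/q)\to H_1(M;\mathbb Z/q)_G .$$
By Step 1 the first group has order at most $q^{\binom n2}$. The second has order $q^{n+\binom n2}$. So $|H_1(M;\mathbb Z/q)|\ge q^n$, and our choice of $q$ gives $b_1(M)\ge n$.

On the other hand, $b_1(M)=b_1(N)\le b_1(N;\mathbb F)=n$. So these numbers all equal $n$, and $H_1(N;\mathbb Z)$ has no $p$-torsion.

The surjection $\pi_1N\to G$ therefore factors through $L=H_1(N;\mathbb Z)/\mathrm{Tors}\cong\mathbb Z^n$, and identifies $G$ with $L/qL$. The group $L_M=H_1(M;\mathbb Z)/\mathrm{Tors}$ maps isomorphically onto $qL$.

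Let $\bar M$ be the cover of $M$ with deck group $L_M$. It is also the cover of $N$ with deck group $L$. So the action of $L_M$ on $\bar M$ extends to an action of $q^{-1}L_M$, for arbitrarily large $q$.

**Step 3: $\bar M$ is acyclic.** This step follows the ideas of [M1] and [QSW].

Fix a prime $\ell$. Each $A=H_j(\bar M;\mathbb F_\ell)$ is a finitely generated module over $\mathbb F_\ell[L_M]=\mathbb F_\ell[t_1^{\pm1},\dots,t_n^{\pm1}]$. Suppose its support has dimension $d\ge1$. After renumbering, $t_1,\dots,t_d$ are algebraically independent on some component of the support. Put $K=\mathbb F_\ell(t_1,\dots,t_d)$. Then
$$A\otimes_{\mathbb F_\ell[t_1^{\pm1},\dots,t_d^{\pm1}]}K$$
has finite positive dimension over $K$. By Step 2 it is a vector space over $\mathbb F_\ell(t_1^{1/q},\dots,t_d^{1/q})$, a field of degree $q^d$ over $K$. This is impossible for large $q$. So $A$ is finite.

Let $j$ be maximal with $H_j(\bar M;\mathbb F_\ell)\neq0$. Some finite-index subgroup $L'\le L_M$ acts trivially on this group. The spectral sequence of the covering gives
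$$H_{n+j}(\bar M/L';\mathbb F_\ell)\cong H_n(L';H_j(\bar M;\mathbb F_\ell))\ne0 .$$
Hence $j=0$.

Thus, for $j>0$, we have $H_j(\bar M;\mathbb Z)\otimes\mathbb F_\ell=0$ for all $\ell$. A nonzero finitely generated $\mathbb Z[L_M]$-module surjects onto a finite field, so $H_j(\bar M;\mathbb Z)=0$.

It follows that the classifying map $M\to T^n$ is a homology isomorphism, and that $\bar M$ is the universal abelian cover.

**Step 4: $M$ must be orientable.** Suppose it is not. Let $M'$ be the orientation cover, with deck involution $\iota$. Actions on $M$ lift to orientation-preserving actions on $M'$ commuting with $\iota$. Apply Steps 1–3 to these.

The involution $\iota$ descends to $M'/G$ and induces the identity on $L/qL=G$. So its action on $L_{M'}=qL$ is congruent to the identity modulo $q$. As $q$ is arbitrarily large, that action is trivial. By Step 3, $H^n(M';\mathbb Z)=\Lambda^nH^1(M';\mathbb Z)$. So $\iota$ preserves orientation, a contradiction.

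**Step 5: finite quotients.** Let $\pi'$ be a finite-index normal subgroup of $\pi=\pi_1M$, and let $M'$ now be the corresponding cover. The discrete degree of symmetry does not decrease on passing to a finite cover [M1, Theorem 1.12]. So the preceding steps apply to $M'$.

The surjection $\pi'/[\pi',\pi']\to\pi'/(\pi'\cap[\pi,\pi])$ is a map between groups isomorphic to $\mathbb Z^n$, so it is an isomorphism. Hence $[\pi,\pi]/[\pi',\pi']$ is finite. It acts freely on the acyclic manifold $\bar M'$, so it is trivial by Smith theory. Thus $\pi/\pi'$ is abelian.

We have shown that $[\pi,\pi]$ is perfect and lies in every finite-index normal subgroup. If $\pi$ is residually finite or virtually solvable, it follows that $[\pi,\pi]=1$. Then $\bar M$ is contractible, and $M$ is homotopy equivalent to $T^n$. Such a manifold is homeomorphic to $T^n$, by the topological rigidity of tori (Hsiang–Wall, Freedman–Quinn, Perelman; see [M1, Section 1]). ∎

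## 5. Proof of Theorem C

Put $Z=Z(\pi)$ and $\Gamma=\pi/Z$. By Theorem A, $Z\cong\mathbb Z^k$ with $k\le n$, each $H_i(\Gamma;\mathbb Z)$ is finitely generated, and $\operatorname{cd}_{\mathbb Q}\Gamma\le n-k$.

Let a finite group $G$ act effectively on $M$. The lifts of its elements to the universal cover form an extension
$$1\to\pi\to E\to G\to1.$$
By the theorem of Borel and Conner–Raymond [LR, Sections 3.1–3.2], the centralizer $C=C_E(\pi)$ is torsion-free. We have
$$C/Z=K:=\ker(G\to\operatorname{Out}(\pi)).$$
By Schur's theorem $C\cong\mathbb Z^k$, so $K$ embeds in $(Z\otimes\mathbb Q)/Z$. Also, finite subgroups of $E$ embed in $\operatorname{Aut}(\pi)$. In particular, so do the point stabilizers of $G$.

Below, "bounded" means bounded in terms of $M$ alone.

### Part 1

Pass to a subgroup of bounded index. By the hypothesis and Minkowski's theorem, we may assume that $\bar G=G/K$ is abelian, and that $G$ acts trivially on $Z$ and on $H_i(\Gamma;\mathbb Z)$ for $i\le n+1$.

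Then $C$ is central in $E$. So $K$ is central in $G$, and it contains $[G,G]$. The group $\bar E=E/C$ is an extension of $\bar G$ with kernel $\Gamma$. By transfer, $\Gamma\to\bar E$ is a rational homology isomorphism.

Fix $\ell\in\operatorname{Hom}(Z,\mathbb Z)$. It extends to $\ell:C\to\mathbb Q$ and induces $\bar\ell:K\to\mathbb Q/\mathbb Z$. Let $e=e_\ell\in H^2(\Gamma;\mathbb Z)$ be as in Section 3.

Let $j\ge0$ be maximal such that $e^j$ is rationally nonzero. It exists by Theorem A, and $2j\le n$. Choose $y\in H_{2j}(\Gamma;\mathbb Z)$ with $\langle e^j,y\rangle>0$. Put
$$\nu=|\operatorname{Tors}H_{2j+1}(\Gamma;\mathbb Z)|,\qquad N_\ell=(j+1)\,\nu\,\langle e^j,y\rangle .$$
These numbers do not depend on $G$.

**Claim.** *For all $a,b\in G$, we have $N_\ell\,\bar\ell([a,b])=0$.*

*Proof.* The elements $a,b$ define a homomorphism $\mathbb Z^2\to\bar G$. Pulling back $\bar E$ gives an extension
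$$1\to\Gamma\to D\to\mathbb Z^2\to1.$$
Let $\tau\in H^2(D;\mathbb Z)$ be the pullback of a generator of $H^2(\mathbb Z^2;\mathbb Z)$. Then $\tau^2=0$.

Apply $\ell$ to the class of the central extension $E\to\bar E$. This gives a class in $H^2(\bar E;\mathbb Q)$ that restricts to $e$ on $\Gamma$, so its $(j+1)$-st power is zero. Its pullback $u\in H^2(D;\mathbb Q)$ thus satisfies $u|_\Gamma=e$ and $u^{j+1}=0$.

The central extension $E/Z\to\bar E$, with kernel $K$, is the pullback of $G\to\bar G$. The pullback of $G\to\bar G$ to $\mathbb Z^2$ has class $\pm[a,b]\in K=H^2(\mathbb Z^2;K)$. So the image of $u$ in $H^2(D;\mathbb Q/\mathbb Z)$ is $\pm\bar\ell([a,b])\,\tau$.

Choose $s\in\mathbb Q$ representing $\pm\bar\ell([a,b])$. Then $u-s\tau$ comes from an integral class. Hence so does
$$(u-s\tau)^{j+1}=-(j+1)\,s\,\tau u^j.\tag{4}$$

The homology spectral sequence of $D\to\mathbb Z^2$ has three columns. Consider its differential
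$$d^2:E^2_{2,2j}=H_{2j}(\Gamma;\mathbb Z)\longrightarrow E^2_{0,2j+1}=H_{2j+1}(\Gamma;\mathbb Z).$$
Its image dies in the homology of $D$, hence in that of $\bar E$, and is therefore torsion. So $\nu y$ survives and is represented by some $Y\in H_{2j+2}(D;\mathbb Z)$. By the multiplicative structure of the spectral sequence,
$$\langle\tau u^j,Y\rangle=\pm\nu\langle e^j,y\rangle .$$
Evaluating (4) on $Y$ gives $N_\ell s\in\mathbb Z$. ∎

Let $N$ be the product of the $N_\ell$ over a basis of $\operatorname{Hom}(Z,\mathbb Z)$. The corresponding maps $\bar\ell$ embed $K$ in $(\mathbb Q/\mathbb Z)^k$. By the claim, $|[G,G]|\le N^k$.

Let $A$ be a maximal abelian subgroup of $G$. It is its own centralizer, and commutators are central. So $g\mapsto[g,\cdot\,]$ is a homomorphism $G\to\operatorname{Hom}(A,[G,G])$ with kernel $A$.

By Mann and Su [MS], there is $r=r(M)$ such that every finite abelian group acting effectively on $M$ has at most $r$ generators. Hence $[G:A]\le N^{kr}$. This proves part 1.

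### Part 2

The inequality $\operatorname{disc-sym}(M)\le n$ and the residually finite case follow from Theorem B. The torus attains the value $n$.

Now let $\operatorname{Out}(\pi)$ be Minkowski; we argue as in [D]. If $G=(\mathbb Z/m)^r$, then $K$ has bounded index in $G$. For large $m$ it therefore contains $(\mathbb Z/m')^r$ with $m'>1$. Since $K\le(\mathbb Q/\mathbb Z)^k$, we get $r\le k$.

If $k=n$, then $\operatorname{cd}_{\mathbb Q}\Gamma=0$, so $\Gamma$ is finite. Schur's theorem gives $\pi\cong\mathbb Z^n$, and hence $M\cong T^n$.

### Part 3

Let $c$ bound the orders of finite subgroups of $\operatorname{Aut}(\pi)$, and hence of $E$.

We use Brown's theorem [Br, Theorem IX.9.3]. For a group with a finite-index subgroup of type FP, it says that the Euler characteristic times the least common multiple of the orders of the finite subgroups is an integer.

Here $\chi(E)=\chi(M)/|G|$. So $|G|$ divides the nonzero integer $c!\,\chi(M)$.

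### Part 4

With $c$ as above, all stabilizers have order at most $c$. By [CPS], a finite group acting effectively on a compact manifold has a nilpotent subgroup of bounded index. (Under (H2), part 1 already provides this.) So we may assume that $G$ is the product of its Sylow subgroups $G_p$.

For $p>c$, the group $G_p$ acts freely; put $H_p=G_p$. For each of the finitely many primes $p\le c$, [CMPS, Theorem 1.3] gives a subgroup $H_p\le G_p$ of bounded index with a bounded number of stabilizers.

Then $H=\prod_pH_p$ has bounded index in $G$. Since $H_x=\prod_{p\le c}(H_p)_x$ for every $x\in M$, it has a bounded number of stabilizers. ∎
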